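\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Lipschitz regularity without ellipticity or gap conditions]{Lipschitz regularity for convex variational integrals without ellipticity or gap conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\ge0$ be a convex, coercive and doubling function on $\R^n$ which is quantitatively strictly convex across its level sets. We prove that locally bounded minimizers of
$$\int_\Omega F(\nabla u)\,dx$$
are locally Lipschitz continuous. We assume no differentiability, no ellipticity along the level sets, and no relation between the lowest and highest growth rates of $F$. The result covers the $p$-Laplacian of an arbitrary norm, sums of powers of seminorms with arbitrary exponents greater than one, and coercive convex polynomials of every degree in every dimension.

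For integrands of $p$-growth we also allow H\"older dependence on $x$ and a forcing term.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be open and let $F\colon\R^n\to[0,\infty)$ be convex. A function $u\in W^{1,1}_{\loc}(\Omega)$ with $F(\nabla u)\in L^1_{\loc}(\Omega)$ is a \textit{local minimizer} for $F$ if
\begin{equation}\label{min}
\int_U F(\nabla u)\,dx\le\int_U F(\nabla u+\nabla\varphi)\,dx
\end{equation}
for every open $U\subset\subset\Omega$ and every $\varphi\in W^{1,1}(\Omega)$ with compact support in $U$. The first question in the regularity theory of \eqref{min} is whether $u$ is locally Lipschitz. Under the bounded slope condition on the boundary values, the Hilbert--Haar theory produces a Lipschitz minimizer from convexity alone \cite{Mir65,Giu03}. Interior estimates have required much more.

If $F$ has $p$-growth, that is,
\begin{equation}\label{pgrowth}
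l|\xi|^p-1\le F(\xi)\le L(|\xi|^p+1),\qquad 1<p<\infty,
\end{equation}
then local minimizers are H\"older continuous \cite{GG82}. They are Lipschitz if, in addition, $F$ is as convex as $|\xi|^p$ in all directions for large $\xi$ \cite{FF97,FFM02}, or if the eigenvalues of $D^2F$ have bounded ratio \cite{MM24}. Both conditions fail for $F=H^p$ when $H$ is a general norm. The orthotropic integrand $\sum_i|\xi_i|^p$ needed separate arguments \cite{Dem16,BBLV18}, and the gradient estimate for Finsler harmonic functions in \cite{Xia14} depends on the smoothness and convexity constants of the norm. For a class of equations without strong monotonicity, Koch and Sch\"affner \cite{KS25} obtained $L^q$ estimates for the gradient.

Without \eqref{pgrowth}, minimizers may be unbounded. Giaquinta \cite{Gia87} and Marcellini (see \cite{Mar91}) found that this happens, when $n\ge6$, for the polynomial
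\begin{equation}\label{giaq}
F(\xi)=\xi_1^2+\dots+\xi_{n-1}^2+\tfrac12\xi_n^4 .
\end{equation}
The theory of $(p,q)$-growth therefore imposes a gap condition on $q/p$ \cite{Mar91,BS20}. The results of \cite{DKK24} on convex polynomials are also of this kind. For bounded minimizers the gap condition can be made independent of $n$ \cite{Cho92,CKP11}, and it is natural to ask when it can be removed. This is known for $\sum_i|\xi_i|^{p_i}$. After work of Ural'tseva and Urdaletova \cite{UU84}, Bousquet and Brasco \cite{BB20} treated arbitrary exponents $p_i\ge2$, and Bousquet, Brasco and Leone \cite{BBL24} arbitrary exponents $1<p_i\le2$. See also \cite{Lie05} and the discussion of it in \cite{BB20}. These proofs rely on the splitting of the integrand along the coordinate axes.

In this paper we remove the ellipticity condition and the gap condition together. We show that bounded minimizers are Lipschitz whenever $F$ is doubling and is quantitatively strictly convex between points at which it takes different values. In particular, the $p$-harmonic functions of every normed space $(\R^n,H)$ are locally Lipschitz. Also, for a coercive convex polynomial of any degree, a minimizer is locally Lipschitz if and only if it is locally bounded. To our knowledge both statements were open.

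The scheme of the proof resembles one for the subelliptic $p$-Laplacian, which is also elliptic in only some directions. We take the use of a power weight from Domokos and Manfredi \cite[Lemmas 3.1, 3.3 and 3.4]{DM20}, who built on \cite{MZGZ09,Zho17}. Working with a regularized problem, they first prove a Caccioppoli inequality weighted by a high power of the vertical derivative. They then use a mixed test function, the product of this weight and a horizontal derivative, to bound one power of the weight by a lower one. H\"older's inequality closes the estimate. In our setting the weight is the distance from $u$ to a Lipschitz envelope of $u$, and the second factor of the test function is the distance to a slightly flatter envelope. The envelopes are those of McShane \cite{McS34}. Comparison with translates is the classical Hilbert--Haar device, and taking a supremum of translates is the sup-convolution of viscosity theory. The two-point inequality that we improve from scale to scale is in the spirit of Ishii and Lions \cite{IL90}.

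We state the results for general integrands in Section 2 and prove them in Sections 3 and 4. The concrete cases are derived in Section 5.

\section{Statements of the Main Results}

Let $F\colon\R^n\to[0,\infty)$ be convex, with
\begin{equation}\label{F0}
F(0)=0,\qquad F(\xi)\to\infty\ \text{ as }|\xi|\to\infty .
\end{equation}
We measure its strict convexity by
$$\J(\xi,\zeta)=\frac{F(\xi)+F(\zeta)}2-F\Big(\frac{\xi+\zeta}2\Big)\ge0 .$$
Our structure conditions are that, for some $\delta\ge0$, $\beta\ge2$ and $0<l\le1\le L$, and for all $\xi,\zeta\in\R^n$,
\begin{align}
F(\pm2\xi)&\le L\,(F(\xi)+\delta),\label{F1}\\
\J(\xi,\zeta)&\ge l\,\frac{|F(\xi)-F(\zeta)|^\beta}{(F(\xi)+F(\zeta))^{\beta-1}}
\qquad\text{if }F(\xi)+F(\zeta)>\delta.\label{F2}
\end{align}
Condition \eqref{F2} is empty when $F(\xi)=F(\zeta)$, so the level sets of $F$ may have faces and corners. It holds for every power $q>1$ of a nonnegative convex function, and for finite sums of such powers (Lemma \ref{lem:examples}). A typical example is
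$$F(\xi)=\sum_{i=1}^k H_i(\xi)^{p_i},\qquad 1<p_i<\infty,$$
where the $H_i$ are seminorms whose sum is a norm.

We write $B_r$ for a Euclidean ball of radius $r$. Balls that appear together are concentric unless their centers are shown. Suprema and oscillations of measurable functions are essential ones.

\begin{theorem}\label{thm:main}
Let $F$ satisfy \eqref{F0}--\eqref{F2} and let $u\in L^\infty_{\loc}(\Omega)$ be a local minimizer for $F$. Then $u$ is locally Lipschitz. Moreover, there is $c=c(n,l,L,\beta)$ such that for every ball $B_r\subset\subset\Omega$
\begin{equation}\label{est:main}
\sup_{B_{r/2}}F(\nabla u)\le c\,\delta+c\max\Big\{F(\xi):|\xi|\le\frac1r\osc_{B_r}u\Big\}.
\end{equation}
\end{theorem}

Under $p$-growth, boundedness is automatic and the integrand may depend on $x$.

\begin{theorem}\label{thm:x}
Let $F\colon\Omega\times\R^n\to[0,\infty)$. Suppose that each $F(x,\cdot)$ is convex, vanishes at $0$, and satisfies \eqref{pgrowth} and \eqref{F2} with $\delta=1$ and with constants independent of $x$. Suppose also that for some $0<\alpha\le1$
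$$|F(x,\xi)-F(y,\xi)|\le L|x-y|^\alpha(|\xi|^p+1).$$
Let $f\in L^m(\Omega)$ with $n<m<\infty$, and let $u\in W^{1,p}_{\loc}(\Omega)$ be a local minimizer of $\int (F(x,\nabla u)-fu)\,dx$. Then for every ball $B_r\subset\subset\Omega$ with $r\le1$
\begin{equation}\label{est:x}
\sup_{B_{r/2}}|\nabla u|\le c\Big(\fint_{B_r}(1+|\nabla u|^p)\,dx\Big)^{1/p},
\end{equation}
where $c$ depends only on $n,p,l,L,\beta,\alpha,m$ and $\|f\|_{L^m(\Omega)}$.
\end{theorem}

\begin{remark}
Boundedness cannot be dropped from Theorem \ref{thm:main}, because \eqref{giaq} satisfies its hypotheses. The conclusion cannot be improved to $C^1$. Indeed, $u=x_1+|x_2|$ is a local minimizer for $F(\xi)=\max_i|\xi_i|^p$, since $F(\xi)\ge|\xi_1|^p$ with equality at $\xi=\nabla u$.

We do not know whether \eqref{F2} can be removed. Theorem \ref{thm:main} does not contain the $(p,q)$-growth results quoted above, which do not assume \eqref{F1} or \eqref{F2}.
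\end{remark}

\section{The proof of Theorem \ref{thm:main}}

In this section $c$ denotes constants depending only on $n,l,L,\beta$. We first prove estimates for \textit{Lipschitz minimizers} in a ball $B$. These are Lipschitz functions on $\overline B$ that satisfy \eqref{min} with $U=B$ for all Lipschitz $\varphi$ with compact support in $B$. Their Lipschitz constants will not enter the estimates.

For $t>0$ and $\omega\geq0$ we use the following notation.
\begin{itemize}
\item $K_t=\{F\le t\}$, a compact convex set with $0$ in its interior.
\item $h_t(z)=\max_{\xi\in K_t}\xi\cdot z\ge0$, the support function of $K_t$.
\item A function $u$ has \textit{property $P(t,\omega)$} in a ball $B$ if
$$u(y)-u(x)\le h_t(y-x)+\omega\qquad\text{for all }x,y\in\overline B.$$
\end{itemize}
A Lipschitz function has property $P(t,0)$ in $B$ if and only if $F(\nabla u)\le t$ a.e.\ in $B$. Every function has property $P(t,\omega)$ when $\omega$ is its oscillation. We shall halve $\omega$ repeatedly, at a summable cost in $t$.

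Call $F$ \textit{normalized} if it satisfies \eqref{F0}--\eqref{F2} with $\delta=1$ and
$$\{|\xi|\le1\}\subset K_1\subset\{|\xi|\le L\sqrt n\}.$$

\begin{lemma}\label{lem:elem}
If $F$ is normalized, then
\begin{align}
|\xi|&\le L\sqrt n\,(F(\xi)+1),\label{N1}\\
F(\xi+\zeta)&\le F(\xi)+2L|\zeta|(F(\xi)+1)&&\text{if }|\zeta|\le1,\label{N2}\\
h_{t+\eps}(z)&\ge h_t(z)+\frac{\eps}{6L}|z|&&\text{if }1\le t\le2,\ 0<\eps\le1.\label{N3}
\end{align}
\end{lemma}

\begin{proof}
By convexity $\xi/(F(\xi)+1)\in K_1$, which gives \eqref{N1}. For a unit vector $e$, \eqref{F1} gives
$$F(\xi+e)\le\tfrac12F(2\xi)+\tfrac12F(2e)\le2L(F(\xi)+1).$$
Convexity on the segment from $\xi$ to $\xi+e$ then gives \eqref{N2}. By \eqref{N2}, we have $\xi+\zeta\in K_{t+\eps}$ whenever $\xi\in K_t$ and $|\zeta|\le\eps/(6L)$. This is \eqref{N3}.
\end{proof}

Let $\Lambda_*=\Lambda_*(n,l,L,\beta)\ge2$ be a constant, which will be enlarged finitely many times. In Lemmas \ref{lem:env}--\ref{lem:half} we assume that $F$ is normalized, that balls are centered at $0$, and that
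\begin{equation}\label{standing}
\begin{gathered}
\Lambda\ge\Lambda_*,\qquad\eps=\Lambda^{-1/(2\beta)},\qquad1\le t\le2,\\
u\text{ is a Lipschitz minimizer in $B_{2\Lambda}$ with property $P(t,1)$ there.}
\end{gathered}
\end{equation}
We take $\Lambda_*$ so large that $\eps\Lambda\ge6L$. Then \eqref{N3} gives, for every $\omega>0$,
\begin{equation}\label{far}
h_t(z)+\omega\le h_{t+\eps}(z)\qquad\text{if }|z|\ge\Lambda\omega.
\end{equation}
On $\overline B_\Lambda$ define the two envelopes
$$\bar u(x)=\max_{y\in\overline B_{2\Lambda}}\big(u(y)-h_t(y-x)\big),\qquad
w(x)=\max_{y\in\overline B_{2\Lambda}}\big(u(y)-h_{t+\eps}(y-x)\big).$$

\begin{lemma}\label{lem:env}
The functions $\bar u$ and $w$ are Lipschitz, and
\begin{gather}
u\le w\le\bar u\le u+1,\label{order}\\
F(\nabla\bar u)\le t\ \text{ a.e.},\qquad F(\nabla w)=t+\eps\ \text{ a.e.\ in }\{w>u\},\label{levels}\\
w(x)=\max_{|z|\le\Lambda}\big(u(x+z)-h_{t+\eps}(z)\big).\label{transl}
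\end{gather}
\end{lemma}

\begin{proof}
The inequalities \eqref{order} follow by taking $y=x$, from $h_t\le h_{t+\eps}$, and from $P(t,1)$. By \eqref{far} and $P(t,1)$, a point $y$ with $|y-x|\ge\Lambda$ contributes at most $u(x)$ to the maximum defining $w(x)$. This gives \eqref{transl}.

Support functions are subadditive, so $\bar u$ has property $P(t,0)$ and $w$ has property $P(t+\eps,0)$. Suppose that $w$ is differentiable at $x\in B_\Lambda$ and that $w(x)>u(x)$. The maximum defining $w(x)$ is then attained at some $y\ne x$. Using the same $y$ at nearby points, we get
$$w(x+s(y-x))\ge w(x)+s\,h_{t+\eps}(y-x)\qquad\text{for small }s>0.$$
Hence $\nabla w(x)\cdot(y-x)\ge h_{t+\eps}(y-x)$. So $\nabla w(x)$ lies on the boundary of $K_{t+\eps}$, where $F=t+\eps$.
\end{proof}

To localize, put
$$\kappa=\frac2\Lambda,\qquad\psi(x)=\kappa|x|,\qquad v=w-u-\psi,\qquad A_k=\{x\in B_\Lambda:v(x)>k\}$$
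for $k\ge0$. By \eqref{order}, we have $v\le1$ everywhere and $v\le0$ outside $B_{\Lambda/2}$. Also $w>u$ on $A_k$. The function $v_+=\max\{v,0\}$ will play the part that the vertical derivative plays in \cite{DM20}.

\begin{lemma}\label{lem:sub}
For every $k\ge0$,
\begin{equation}\label{sub}
\int_{A_k}F(\nabla w)\,dx\le\int_{A_k}F(\nabla u+\nabla\psi)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Write $E(g)=\int_{B_\Lambda}F(\nabla g)\,dx$. Let $(z_j)_{j\ge1}$ be dense in $\overline B_\Lambda$ and put $u_j=u(\cdot+z_j)-h_{t+\eps}(z_j)$. Each $u_j$ is a Lipschitz minimizer in $B_\Lambda$, and $\sup_ju_j=w$ by \eqref{transl}. Define
$$g_0=u+\psi+k,\qquad g_j=\max\{g_{j-1},u_j\}.$$
Outside $B_{\Lambda/2}$ we have $u_j\le w\le g_0\le g_{j-1}$. Thus $\min\{g_{j-1},u_j\}$ is a competitor for $u_j$, and
$$E(g_j)=E(g_{j-1})+E(u_j)-E(\min\{g_{j-1},u_j\})\le E(g_{j-1}).$$
The $g_j$ are uniformly Lipschitz and converge to $\max\{g_0,w\}$. By lower semicontinuity, $E(\max\{g_0,w\})\le E(g_0)$. The function $\max\{g_0,w\}$ equals $w$ on $A_k$ and $g_0$ elsewhere, so this is \eqref{sub}.
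\end{proof}

The next lemma is the weighted Caccioppoli inequality. It controls only the quantity
$$D=|F(\nabla w)-F(\nabla u)|.$$

\begin{lemma}\label{lem:cacc}
For every $k\ge0$ and $N\ge1$,
\begin{align}
\int_{A_k}D\,dx&\le c\,\kappa^{1/\beta}|A_k|,\label{cacc1}\\
\int_{B_\Lambda}v_+^N\,D\,dx&\le c\,\kappa^{1/\beta}\int_{B_\Lambda}v_+^N\,dx.\label{cacc2}
\end{align}
\end{lemma}

\begin{proof}
Put $W=F(\nabla u)+F(\nabla w)$. By \eqref{levels}, we have $1<W\le D+6$ a.e.\ in $A_k$. Split the convexity defect into two terms:
\begin{multline*}
\int_{A_k}\J(\nabla u,\nabla w)\,dx=\frac12\int_{A_k}\big(F(\nabla w)-F(\nabla u)\big)\,dx\\
+\int_{A_k}\Big(F(\nabla u)-F\Big(\frac{\nabla u+\nabla w}2\Big)\Big)dx=(R_1)+(R_2).
\end{multline*}
By \eqref{sub} and \eqref{N2},
$$(R_1)\le c\kappa\int_{A_k}W\,dx.$$
Comparing $u$ with $u+\frac12(v-k)_+$ gives
$$\int_{A_k}F(\nabla u)\,dx\le\int_{A_k}F\Big(\frac{\nabla u+\nabla w}2-\frac{\nabla\psi}2\Big)dx.$$
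So \eqref{N2} gives the same bound for $(R_2)$. Since $W>1$ on $A_k$, we may use \eqref{F2}. Together with H\"older's inequality it yields
$$\int_{A_k}D\,dx\le\Big(\int_{A_k}\frac{D^\beta}{W^{\beta-1}}\,dx\Big)^{\frac1\beta}\Big(\int_{A_k}W\,dx\Big)^{1-\frac1\beta}\le c\kappa^{1/\beta}\int_{A_k}(D+6)\,dx.$$
All these integrals are finite. If $\Lambda_*$ is large, the term with $D$ on the right can be absorbed, and \eqref{cacc1} follows. Multiplying \eqref{cacc1} by $Nk^{N-1}$ and integrating over $k>0$ gives \eqref{cacc2}.
\end{proof}

A mixed test function now lowers the power of the weight.

\begin{lemma}\label{lem:mixed}
For every $N\ge1$,
\begin{equation}\label{mixed}
\eps\int_{B_\Lambda}v_+^{N+1}\,dx\le c\,(N+2)\,\kappa^{1/\beta}\int_{B_\Lambda}v_+^N\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi=v_+^{N+1}(\bar u-u)$, which is Lipschitz and supported in $\overline B_{\Lambda/2}$. Then
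$$\nabla\varphi=a\,(\nabla\bar u-\nabla u)+b\,(\nabla w-\nabla\psi-\nabla u),$$
where
$$a=v_+^{N+1},\qquad b=(N+1)v_+^N(\bar u-u).$$
By \eqref{order}, $a$ and $b$ are nonnegative and $a+b\le(N+2)v_+^N\le N+2$. For $s=1/(N+2)$, the vector $\nabla u+s\nabla\varphi$ is therefore a convex combination of $\nabla u$, $\nabla\bar u$ and $\nabla w-\nabla\psi$, with weights $1-sa-sb$, $sa$ and $sb$. Minimality and convexity give
\begin{multline*}
0\le\int_{A_0}a\,\big(F(\nabla\bar u)-F(\nabla u)\big)\,dx\\
+\int_{A_0}b\,\big(F(\nabla w-\nabla\psi)-F(\nabla u)\big)\,dx=(R_1)+(R_2).
\end{multline*}
By \eqref{levels}, $F(\nabla\bar u)\le F(\nabla w)-\eps$ a.e.\ in $A_0$. Hence
$$(R_1)\le\int_{A_0}a\,(D-\eps)\,dx.$$
By \eqref{N2} and $F(\nabla w)\le3$,
$$(R_2)\le\int_{A_0}b\,(D+c\kappa)\,dx.$$
It follows that
$$\eps\int_{A_0}a\,dx\le(N+2)\int_{A_0}v_+^N(D+c\kappa)\,dx.$$
Now \eqref{cacc2} and $\kappa\le\kappa^{1/\beta}$ give \eqref{mixed}.
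\end{proof}

\begin{lemma}\label{lem:half}
Under the assumptions \eqref{standing},
$$u(y)-u(0)\le h_{t+\eps}(y)+\tfrac12\qquad\text{for all }y\in\overline B_{2\Lambda}.$$
\end{lemma}

\begin{proof}
The assertion says that $v(0)\le\frac12$. Fix $N$ by $N+1=2\beta(n+1)$. By H\"older's inequality,
$$\int_{B_\Lambda}v_+^N\,dx\le\Big(\int_{B_\Lambda}v_+^{N+1}\,dx\Big)^{\frac N{N+1}}|B_\Lambda|^{\frac1{N+1}}.$$
Inserting this in \eqref{mixed}, we obtain
\begin{equation}\label{small}
\int_{B_\Lambda}v_+^{N+1}\,dx\le\Big(\frac{c\,\kappa^{1/\beta}}{\eps}\Big)^{N+1}|B_\Lambda|\le c\,\Lambda^{n-\frac{N+1}{2\beta}}=\frac c\Lambda .
\end{equation}

We pass to a pointwise bound by the level set argument of De Giorgi and Stampacchia. By \eqref{N1} and \eqref{levels}, $|\nabla v|\le c(D+1)$ a.e.\ in $A_k$. So \eqref{cacc1} gives $\int_{A_k}|\nabla v|\,dx\le c|A_k|$. Put $I(k)=\int_{B_\Lambda}(v-k)_+\,dx$. The H\"older and Sobolev inequalities give
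$$I(k)\le c|A_k|^{1/n}\int_{A_k}|\nabla v|\,dx\le c|A_k|^{1+1/n}.$$
The function $I$ is Lipschitz, with $I'(k)=-|A_k|$ for a.e.\ $k$. Therefore $(I^{1/(n+1)})'\le-1/c$ a.e.\ on $(0,\max v)$. Consequently
$$\max v\le\tfrac14+c\,I(\tfrac14)^{1/(n+1)}.$$
Since $(v-\frac14)_+\le4^Nv_+^{N+1}$, estimate \eqref{small} gives $I(\frac14)\le c/\Lambda$. Thus $\max v\le\frac12$ if $\Lambda_*$ is large.
\end{proof}

The constant $\Lambda_*$ is now fixed. In the next lemma we iterate Lemma \ref{lem:half} in coordinates adapted to the set $K_t$. This choice of coordinates is the reason why no gap condition appears.

\begin{lemma}\label{lem:iter}
There is $c_0=c_0(n,l,L,\beta)\ge1$ with the following property. Let $F$ satisfy \eqref{F0}--\eqref{F2}. Let $t,\rho,\omega>0$ be such that $t\ge\delta$ and $\{|\xi|\le\rho\}\subset K_t$. Let $u$ be a Lipschitz minimizer in $B_r$ with property $P(t,\omega)$ there, and suppose that
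$$\theta:=\frac{\omega}{\rho\,r}\le c_0^{-2\beta}.$$
Then
\begin{equation}\label{iter}
F(\nabla u)\le t\,\big(1+c_0\,\theta^{1/(2\beta)}\big)\le2t\qquad\text{a.e.\ in }B_{r/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $\xi\in K_t$, then \eqref{F1} gives $F(-2\xi)\le2Lt$, and so $F(-\xi/L)\le t$ by convexity. Hence the symmetric body $K'=K_t\cap(-K_t)$ contains $L^{-1}K_t$. By John's theorem \cite{Joh48}, there is an invertible matrix $T$ such that
$$T\{|\xi|\le1\}\subset K'\subset\sqrt n\,T\{|\xi|\le1\}.$$
It follows that $\widetilde F(\xi)=F(T\xi)/t$ is normalized. Let $S$ be the transpose of $T^{-1}$. Since $\{|\xi|\le\rho\}\subset K'$, we have $\|S\|\le\sqrt n/\rho$.

Fix $x_0\in B_{r/2}$ and put
$$R=\frac{\rho r}{2\sqrt n},\qquad\tilde u(y)=u(x_0+Sy)\quad\text{for }|y|\le R.$$
Then $\widetilde F(\nabla\tilde u(y))=F(\nabla u(x_0+Sy))/t$, and $\tilde u$ is a Lipschitz minimizer for $\widetilde F$ in $B_R$. The support function of $\{\widetilde F\le1\}$ is $z\mapsto h_t(Sz)$. So $\tilde u$ has property $P(1,\omega)$ in $B_R$ relative to $\widetilde F$. For the rest of the proof, $P$ and $h$ refer to $\widetilde F$.

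For $j\ge0$ define
$$\omega_j=2^{-j}\omega,\qquad\Lambda_j=\frac{2^{j/2}R}{16\,\omega}=\frac{2^{j/2}}{32\sqrt n\,\theta},\qquad\eps_j=\Lambda_j^{-1/(2\beta)},$$
and
$$t_j=1+\sum_{i<j}\eps_i,\qquad R_j=R-2\sum_{i<j}\Lambda_i\omega_i .$$
Then $R_j\ge R-\frac R8\sum_i2^{-i/2}>R/2$. If $c_0$ is large, then $\Lambda_j\ge\Lambda_*$ for all $j$ and $\sum_j\eps_j\le c_0\theta^{1/(2\beta)}\le1$.

We claim that $\tilde u$ has property $P(t_j,\omega_j)$ in $B_{R_j}$. This is true for $j=0$. Assume it for $j$, and let $x,y\in\overline B_{R_{j+1}}$. The function $z\mapsto\tilde u(x+\omega_jz)/\omega_j$ satisfies \eqref{standing} with $\Lambda=\Lambda_j$ and $t=t_j$. If $|y-x|\le2\Lambda_j\omega_j$, Lemma \ref{lem:half} gives
$$\tilde u(y)-\tilde u(x)\le h_{t_{j+1}}(y-x)+\omega_{j+1}.$$
If $|y-x|>2\Lambda_j\omega_j$, the same inequality follows from $P(t_j,\omega_j)$ and \eqref{far}. This proves the claim.

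Letting $j\to\infty$, we find that $\tilde u$ has property $P(1+c_0\theta^{1/(2\beta)},0)$ in $B_{R/2}$. Thus \eqref{iter} holds a.e.\ in a neighborhood of $x_0$. Since $x_0\in B_{r/2}$ was arbitrary, the lemma follows.
\end{proof}

To reach general minimizers we use the Hilbert--Haar theorem in the following form \cite{Mir65}, \cite[Chapter 1]{Giu03}. \textit{If $F$ is convex, $B$ is a ball and $g$ is smooth near $\overline B$, then $\int_BF(\nabla\,\cdot\,)\,dx$ attains its minimum among the Lipschitz functions equal to $g$ on $\partial B$.} For strictly convex $F$, the Lipschitz constant of the minimizer is bounded in terms of $g$ and $B$ only. The general case follows by adding $\tau|\xi|^2$ to $F$ and letting $\tau\to0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\omega=\osc_{B_r}u>0$. Put
$$\rho=\frac{4c_0^{2\beta}\omega}r,\qquad t=\tau+\delta+\max_{|\xi|\le\rho}F(\xi),$$
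where $\tau>0$ is arbitrary. Let $B=B_{3r/4}$ and let $g_j$ be mollifications of $u$ with radii tending to $0$. By Jensen's inequality,
$$\limsup_j\int_BF(\nabla g_j)\,dx\le\int_BF(\nabla u)\,dx.$$
Let $u_j$ be the Hilbert--Haar minimizer in $B$ with boundary values $g_j$. Since $F\ge F(0)$, truncating $u_j$ at the infimum and supremum of $u$ over $B_r$ does not increase its energy. So we may assume that $\osc_Bu_j\le\omega$, and then $u_j$ has property $P(t,\omega)$. Applying Lemma \ref{lem:iter} in the balls $B_{r/4}(x)$, $x\in B_{r/2}$, we get
$$F(\nabla u_j)\le2t\qquad\text{a.e.\ in }B_{r/2}.$$

Taking $\zeta=0$ in \eqref{F2} gives $F(\xi/2)\le(\frac12-l)F(\xi)$ for all large $\xi$. Hence $F$ has superlinear growth, and a subsequence of $u_j$ converges weakly in $W^{1,1}(B)$ to some $u_*$. The limit satisfies
$$u_*-u\in W_0^{1,1}(B),\qquad\int_BF(\nabla u_*)\,dx\le\int_BF(\nabla u)\,dx.$$
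Since $K_{2t}$ is closed and convex, also $F(\nabla u_*)\le2t$ a.e.\ in $B_{r/2}$.

Minimizers need not be unique, so $u_*$ may differ from $u$. However, comparing $u$ with $(u+u_*)/2$ shows that $\int_B\J(\nabla u,\nabla u_*)\,dx\le0$. By \eqref{F2}, at a.e.\ point of $B$ either $F(\nabla u)\le\delta$ or $F(\nabla u)=F(\nabla u_*)$. Therefore $F(\nabla u)\le2t$ a.e.\ in $B_{r/2}$.

Finally, let $\tau\to0$ and apply \eqref{F1} a bounded number of times to replace $\rho$ by $\omega/r$. This gives \eqref{est:main}. By \eqref{F0}, $\nabla u$ is locally bounded.
\end{proof}

\section{The proof of Theorem \ref{thm:x}}

We freeze the coefficients. The usual Campanato iteration is not available, because minimizers of the frozen problem need not be $C^1$. In its place we use the fact that the factor in \eqref{iter} is close to $1$.

We need the following estimate of Giaquinta and Giusti \cite{GG82}, \cite[Chapter 7]{Giu03}, combined with Poincar\'e's inequality. \textit{If $F$ satisfies \eqref{pgrowth} and $v\in W^{1,p}(B_r)$ is a local minimizer for $F$, then}
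\begin{equation}\label{DG}
\osc_{B_{r/2}}v\le c(n,p,l,L)\,r\Big(\fint_{B_r}(1+|\nabla v|^p)\,dx\Big)^{1/p}.
\end{equation}

In this section constants may depend on the quantities listed in Theorem \ref{thm:x}. Fix $x_0\in B_{r/2}$ and put
$$F_0=F(x_0,\cdot),\qquad G=\max\{F_0,1\}.$$
By \eqref{pgrowth}, $G(\xi)$ is comparable to $1+|\xi|^p$, and $F_0$ satisfies \eqref{F0} and \eqref{F1} with $\delta=1$ and a larger constant in place of $L$. The symbols $\J$, $K_t$ and $P$ now refer to $F_0$. For a small constant $r_*\le1/2$, to be chosen below, define
$$r_j=16^{-j}r_*r,\qquad B^j=B_{r_j}(x_0),\qquad e_j=\fint_{B^j}G(\nabla u)\,dx\ge1.$$
Let $u_j$ minimize $\int_{B^j}F_0(\nabla\,\cdot\,)\,dx$ in $u+W_0^{1,p}(B^j)$. Then $\fint_{B^j}G(\nabla u_j)\,dx\le2e_j$.

\begin{lemma}\label{lem:freeze}
Let $\gamma=\min\{\alpha,1-n/m\}$ and $\sigma=\gamma/(2\beta)$. There is a constant $c_1\ge2L$, independent of $r_*$, such that for all $j\ge0$
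\begin{gather}
\fint_{B^j}|G(\nabla u)-G(\nabla u_j)|\,dx\le c_1r_j^{2\sigma}e_j,\label{close}\\
G(\nabla u_j)\le c_1e_j\qquad\text{a.e.\ in }B_{r_j/4}(x_0).\label{rough}
\end{gather}
\end{lemma}

\begin{proof}
By the H\"older and Sobolev inequalities,
$$\int_{B^j}|f||u-u_j|\,dx\le c\,r_j^{1-n/m}\int_{B^j}|\nabla u-\nabla u_j|\,dx\le c\,r_j^\gamma e_j|B^j|.$$
The minimality of $u$ and the H\"older continuity of $F$ in $x$ now give
$$\fint_{B^j}\big(F_0(\nabla u)-F_0(\nabla u_j)\big)\,dx\le c\,r_j^\gamma e_j.$$
Comparing $u_j$ with $(u+u_j)/2$, we deduce that
$$\fint_{B^j}\J(\nabla u,\nabla u_j)\,dx\le c\,r_j^\gamma e_j.$$
Put $W=F_0(\nabla u)+F_0(\nabla u_j)$. Where $W\le1$, the integrand in \eqref{close} vanishes. Where $W>1$, it is at most $c\,\J(\nabla u,\nabla u_j)^{1/\beta}W^{1-1/\beta}$ by \eqref{F2}. H\"older's inequality gives \eqref{close}. Estimate \eqref{rough} follows from \eqref{DG} and Theorem \ref{thm:main}.
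\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:x}]
Take $r_*$ so small that
\begin{equation}\label{rstar}
2\cdot16^nc_1r_j^{2\sigma}\le r_{j+1}^\sigma\qquad\text{for all }j\ge0.
\end{equation}
Put $\mu_j=r_j^{\sigma/(n+1)}$ and
$$t_1=c_1e_0,\qquad t_{j+1}=t_j\big(1+c_2\,\mu_j^{1/(2\beta)}\big),$$
where $c_2$, independent of $r_*$, is determined below. We claim that for all $j\ge1$
\begin{equation}\label{claim}
\fint_{B^j}\big(G(\nabla u)-t_j\big)_+\,dx\le r_j^\sigma t_j.
\end{equation}
For $j=1$ this follows from \eqref{close} and \eqref{rough} for $u_0$, together with \eqref{rstar}.

Assume \eqref{claim} for some $j$. Then $e_j\le2t_j$, and by \eqref{close} and \eqref{rstar}
$$\fint_{B^j}\big(G(\nabla u_j)-t_j\big)_+\,dx\le2r_j^\sigma t_j.$$
We may assume that $\mu_j\le1/8$. For $|x-x_0|\le r_j/8$, let $g(x)$ be the mean value of $u_j$ over $B_{\mu_jr_j}(x)$. Jensen's inequality gives
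$$F_0(\nabla g)\le t_j+2\mu_j^{-n}r_j^\sigma t_j=t_j(1+2\mu_j)=:t.$$
By \eqref{rough}, $|u_j-g|\le c\mu_jr_jt_j^{1/p}$. Hence $u_j$ is a Lipschitz minimizer in $B_{r_j/8}(x_0)$ with property $P(t,\omega)$, where $\omega=c\mu_jr_jt^{1/p}$.

Since $t\ge2L$, \eqref{pgrowth} shows that $K_t$ contains the ball of radius $\rho=(t/2L)^{1/p}$ about $0$. If $r_*$ is small, Lemma \ref{lem:iter} therefore applies, with $\theta=c\mu_j$. For a suitable $c_2$ it gives
$$G(\nabla u_j)\le t_{j+1}\qquad\text{a.e.\ in }B^{j+1}.$$
Using \eqref{close} and \eqref{rstar} once more, we get
$$\fint_{B^{j+1}}\big(G(\nabla u)-t_{j+1}\big)_+\,dx\le16^nc_1r_j^{2\sigma}e_j\le r_{j+1}^\sigma t_{j+1}.$$
This proves \eqref{claim}.

The numbers $\mu_j$ decrease geometrically, so $t_j\le ct_1$ for all $j$. Consequently
$$\fint_{B^j}|\nabla u|^p\,dx\le ce_j\le ce_0\le c\fint_{B_r}(1+|\nabla u|^p)\,dx\qquad\text{for all }j.$$
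Taking $x_0$ to be a Lebesgue point of $|\nabla u|^p$ and letting $j\to\infty$, we obtain \eqref{est:x}.
\end{proof}

\section{The case of norms, anisotropic sums and convex polynomials}

It remains to verify the structure conditions for the integrands named in the introduction.

\begin{lemma}\label{lem:examples}
{\rm(1)} Let $\Phi_1,\dots,\Phi_k\ge0$ be convex functions and let $q_1,\dots,q_k>1$. Then $F=\sum_i\Phi_i^{q_i}$ satisfies \eqref{F2} with $\delta=0$, $\beta=2$, and $l$ depending only on the $q_i$.

{\rm(2)} Let $F\ge0$ be a convex polynomial of degree $d\ge2$ with $F(0)=0$. Then $F$ satisfies \eqref{F1} and \eqref{F2} with $\delta=0$, $\beta=d$, and $l,L$ depending only on $d$.
\end{lemma}

\begin{proof}
(1) Consider first a single term $\Phi^q$, and put $a=\Phi(\xi)$, $b=\Phi(\zeta)$. If $a+b>0$, then
$$\J(\xi,\zeta)\ge\frac{a^q+b^q}2-\Big(\frac{a+b}2\Big)^q\ge l\,\frac{(a^q-b^q)^2}{a^q+b^q}.$$
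For the last inequality we may take $a=1+s$ and $b=1-s$ with $|s|\le1$, by homogeneity, and then both sides are comparable to $s^2$. For a sum, $\J$ is additive. The Cauchy--Schwarz inequality $(\sum_iD_i)^2\le(\sum_iD_i^2/W_i)(\sum_iW_i)$, valid for $W_i>0$, completes the proof.

(2) If a polynomial of one variable has degree at most $d$ and is bounded by $M$ on $[0,1]$, then it is bounded by $c_dM|s|^d$ for $|s|\ge1$. Applied to $s\mapsto F(s\xi)$, with $M=F(\xi)$, this gives \eqref{F1}.

For \eqref{F2}, write $W=F(\xi)+F(\zeta)$, $\J=\J(\xi,\zeta)$ and
$$\phi(s)=F\Big(\frac{\xi+\zeta}2+s\,\frac{\xi-\zeta}2\Big)=\phi(0)+\phi'(0)s+\pi(s).$$
The polynomial $\pi$ is convex and nonnegative, and $\pi(1)+\pi(-1)=2\J$. So $0\le\pi\le2\J$ on $[-1,1]$. Since $\phi\ge0$ on the whole line and $\phi(0)\le W$,
$$|\phi'(0)|\,s\le W+2c_d\,\J s^d\qquad\text{for all }s\ge1.$$
Note that $\J\le W$. Take $s=(W/\J)^{1/d}$, or let $s\to\infty$ if $\J=0$. This gives $|\phi'(0)|\le c\J^{1/d}W^{1-1/d}$. Hence
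$$|F(\xi)-F(\zeta)|\le2|\phi'(0)|+2\J\le c\,\J^{1/d}W^{1-1/d},$$
which is \eqref{F2}.
\end{proof}

\begin{theorem}\label{thm:norm}
Let $H$ be a norm on $\R^n$ and let $1<p<\infty$. Every local minimizer $u$ for $H^p$ is locally Lipschitz. If $B_r^\circ\subset\subset\Omega$ is a ball for the dual norm, then
$$\sup_{B^\circ_{r/2}}H(\nabla u)\le\frac{c(n,p)}r\,\osc_{B_r^\circ}u .$$
\end{theorem}

\begin{proof}
By John's theorem and a linear change of variables, we may assume that $|\xi|\le H(\xi)\le\sqrt n|\xi|$. By \eqref{DG}, $u$ is locally bounded. Conditions \eqref{F0}--\eqref{F2} hold with $\delta=0$ and with constants depending only on $p$. The dual norm is at most the Euclidean norm, so $B_{r/2}(x)\subset B_r^\circ$ for $x\in B^\circ_{r/2}$. Apply \eqref{est:main} in these balls.
\end{proof}

In the same way, Theorem \ref{thm:x} applies in local coordinates to $p$-harmonic functions on a manifold with a H\"older continuous field of norms and a H\"older continuous positive density. An example is a Lie group with Haar measure and an arbitrary left-invariant norm on its tangent bundle.

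\begin{theorem}\label{thm:sum}
Let $H_1,\dots,H_k$ be seminorms on $\R^n$ whose sum is a norm. Let $1<p_i<\infty$ and $\delta_i\ge0$ be arbitrary. Then every locally bounded local minimizer for
$$F(\xi)=\sum_{i=1}^k\big(H_i(\xi)-\delta_i\big)_+^{p_i}$$
is locally Lipschitz.
\end{theorem}

\begin{proof}
Condition \eqref{F0} is clear, and \eqref{F1} follows from $(2s-\delta_i)_+\le2(s-\delta_i)_++\delta_i$. Condition \eqref{F2} is Lemma \ref{lem:examples}(1). Apply Theorem \ref{thm:main}.
\end{proof}

The choice $H_i(\xi)=|\xi_i|$, $\delta_i=0$ includes exponents on both sides of $2$, a case covered by neither \cite{BB20} nor \cite{BBL24}.

\begin{theorem}\label{thm:poly}
Let $F$ be a convex polynomial on $\R^n$, of any degree, with $F(\xi)\to\infty$ as $|\xi|\to\infty$. A local minimizer for $F$ is locally Lipschitz if and only if it is locally bounded. If $D^2F$ is positive definite everywhere, then every locally bounded local minimizer is real analytic.
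\end{theorem}

\begin{proof}
Let $\xi_0$ be a minimum point of $F$. Replacing $F$ by $F(\xi_0+\cdot)-F(\xi_0)$ and $u$ by $u-\xi_0\cdot x$, we may assume \eqref{F0}. The first assertion then follows from Lemma \ref{lem:examples}(2) and Theorem \ref{thm:main}. The second follows from the classical theorem that Lipschitz minimizers of an analytic integrand with positive definite Hessian are analytic \cite{Mor66}.
\end{proof}

\begin{thebibliography}{MZGZ09}

\bibitem[BS20]{BS20} P. Bella and M. Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE 13 (2020), 2241--2257.

\bibitem[BB20]{BB20} P. Bousquet and L. Brasco, \emph{Lipschitz regularity for orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. 36 (2020), 1989--2032.

\bibitem[BBL24]{BBL24} P. Bousquet, L. Brasco and C. Leone, \emph{Singular orthotropic functionals with nonstandard growth conditions}, Rev. Mat. Iberoam. 40 (2024).

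\bibitem[BBLV18]{BBLV18} P. Bousquet, L. Brasco, C. Leone and A. Verde, \emph{On the Lipschitz character of orthotropic $p$-harmonic functions}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem[CKP11]{CKP11} M. Carozza, J. Kristensen and A. Passarelli di Napoli, \emph{Higher differentiability of minimizers of convex variational integrals}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 395--411.

\bibitem[Cho92]{Cho92} H. J. Choe, \emph{Interior behaviour of minimizers for certain functionals with nonstandard growth}, Nonlinear Anal. 19 (1992), 933--945.

\bibitem[DKK24]{DKK24} C. De Filippis, L. Koch and J. Kristensen, \emph{Quantified Legendreness and the regularity of minima}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[Dem16]{Dem16} F. Demengel, \emph{Lipschitz interior regularity for the viscosity and weak solutions of the pseudo $p$-Laplacian equation}, Adv. Differential Equations 21 (2016), 373--400.

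\bibitem[DM20]{DM20} A. Domokos and J. J. Manfredi, \emph{$C^{1,\alpha}$-subelliptic regularity on $\mathrm{SU}(3)$ and compact, semi-simple Lie groups}, Anal. Math. Phys. 10 (2020); arXiv:1808.07113.

\bibitem[FF97]{FF97} I. Fonseca and N. Fusco, \emph{Regularity results for anisotropic image segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997), 463--499.

\bibitem[FFM02]{FFM02} I. Fonseca, N. Fusco and P. Marcellini, \emph{An existence result for a nonconvex variational problem via regularity}, ESAIM Control Optim. Calc. Var. 7 (2002), 69--95.

\bibitem[Gia87]{Gia87} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. 59 (1987), 245--248.

\bibitem[GG82]{GG82} M. Giaquinta and E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982), 31--46.

\bibitem[Giu03]{Giu03} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

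\bibitem[IL90]{IL90} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem[Joh48]{Joh48} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, Studies and Essays Presented to R. Courant, Interscience, 1948, 187--204.

\bibitem[KS25]{KS25} L. Koch and M. Sch\"affner, \emph{Regularity for monotone operators and applications to homogenization of $p$-Laplace type equations}, arXiv:2504.18401.

\bibitem[Lie05]{Lie05} G. M. Lieberman, \emph{Gradient estimates for anisotropic elliptic equations}, Adv. Differential Equations 10 (2005), 767--812.

\bibitem[Mar91]{Mar91} P. Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations 90 (1991), 1--30.

\bibitem[MM24]{MM24} G. Marino and S. Mosconi, \emph{Lipschitz regularity for solutions of a general class of elliptic equations}, Calc. Var. Partial Differential Equations 63 (2024).

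\bibitem[McS34]{McS34} E. J. McShane, \emph{Extension of range of functions}, Bull. Amer. Math. Soc. 40 (1934), 837--842.

\bibitem[MZGZ09]{MZGZ09} G. Mingione, A. Zatorska-Goldstein and X. Zhong, \emph{Gradient regularity for elliptic equations in the Heisenberg group}, Adv. Math. 222 (2009), 62--129.

\bibitem[Mir65]{Mir65} M. Miranda, \emph{Un teorema di esistenza e unicit\`a per il problema dell'area minima in $n$ variabili}, Ann. Scuola Norm. Sup. Pisa 19 (1965), 233--249.

\bibitem[Mor66]{Mor66} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem[UU84]{UU84} N. N. Ural'tseva and A. B. Urdaletova, \emph{The boundedness of the gradients of generalized solutions of degenerate quasilinear nonuniformly elliptic equations}, Vestnik Leningrad Univ. Math. 16 (1984), 263--270.

\bibitem[Xia14]{Xia14} C. Xia, \emph{Local gradient estimate for harmonic functions on Finsler manifolds}, Calc. Var. Partial Differential Equations 51 (2014), 849--865.

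\bibitem[Zho17]{Zho17} X. Zhong, \emph{Regularity for variational problems in the Heisenberg group}, arXiv:1711.03284.

\end{thebibliography}
\end{document}
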